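\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\newcommand\E{\operatorname{\mathbb E}}
\renewcommand\P{\operatorname{\mathbb P}}
\newcommand\Var{\operatorname{Var}}
\newcommand\Po{\operatorname{Po}}
\newcommand\Bin{\operatorname{Bin}}
\newcommand\aut{\operatorname{aut}}
\newcommand\St{\operatorname{St}}
\newcommand\occ{\operatorname{occ}}
\newcommand\dist{\operatorname{dist}}
\newcommand\cH{\mathcal H}
\newcommand\cT{\mathcal T}
\newcommand\bS{\mathbf S}
\newcommand\bT{\mathbf T}
\newcommand\se{\mathsf e}
\newcommand\eps{\varepsilon}
\newcommand\dd{\,\mathrm d}
\newcommand\dto{\overset{\mathrm d}{\longrightarrow}}

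\title[Fluctuations of the independence number]
{On the fluctuations of the independence number of sparse random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the independence number of the random graph $G(n,c/n)$ is
asymptotically normal for every $c>0$, with variance asymptotic to a positive
constant times $n$. The same holds for $G(n,m)$, and the limiting independence
ratio is a continuously differentiable function of $c$. The proof uses no decay
of correlations. It studies the probability that the root of a tree attached to
the graph is essential, and shows that these probabilities determine the
expected gain from attaching the tree.
\end{abstract}

\maketitle

\section{Introduction}

Let $I(G)$ be the \emph{independence number} of a graph $G$, the largest number
of pairwise non-adjacent vertices. For the random graph $G(n,c/n)$, Bayati,
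Gamarnik and Tetali \cite{BGT} proved that
\begin{equation}\label{lln}
 \nu(c):=\lim_{n\to\infty}\frac1n\E I\bigl(G(n,c/n)\bigr)
\end{equation}
exists for every $c>0$. Our main result, Theorem~\ref{T1}, is the corresponding
central limit theorem: for every $c>0$,
\[
 \frac{I(G(n,c/n))-\E I(G(n,c/n))}{\sqrt n}\dto N\bigl(0,\sigma^2(c)\bigr),
 \qquad 0<\sigma^2(c)<\infty .
\]

Our starting point is Janson's paper \cite{J20} on random trees. There a node is
called \emph{essential} if every maximum independent set of its fringe subtree
contains it. The independence number counts the essential nodes, and a strong
law follows for family trees of Crump--Mode--Jagers processes; a central limit
theorem is named as the next goal. Asymptotic normality is known for uniform
random trees \cite{P99}, and for random recursive trees and binary search trees
\cite{FHMN}. See \cite{IKM,BC} for fluctuations of general branching processes.
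Here we pursue the question for graphs with cycles, where the recursion for
essential nodes no longer determines the answer.

For $G(n,c/n)$, the earlier results concern the range in which the problem
reduces to one about trees. The case $c<1$ goes back to Pittel \cite{P90}. For
$c<e$, leaf removal leaves a negligible core \cite{KS,AFP}, so the independence
number and the matching number have sum $n-o(\sqrt n)$ with high probability.
Asymptotic normality then follows from the theorem of Glasgow, Kwan, Sah and
Sawhney \cite{GKSS} on the matching number. We know of no previous central limit
theorem for any $c>e$. Central limit theorems for other optimization problems
\cite{Cao} and for the ferromagnetic Ising model \cite{Ising} concern replica
symmetric models. Independent sets behave differently: for large $c$, local
algorithms find only about half of the optimum \cite{RV}. Gaussian fluctuations
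in the presence of replica symmetry breaking are known for dense spin glasses
with an external field \cite{CDP}, where the Parisi formula is available. Note
also that the independence number of a random regular graph of large degree has
bounded fluctuations \cite{DSS}.

The proof has three parts. First, an orthogonal expansion in the manner of
\cite{J94} reduces the theorem to showing that, after a bounded random
perturbation, the expected gain from attaching a fixed tree to the graph has a
deterministic limit (Section~\ref{Smain}). Second, we show that the probability
that the root of such a tree is essential has a deterministic limit
(Sections~\ref{Sext}--\ref{Sproof}). It is read off from the exponential rate at
which vertices of high degree become rare in nearly maximum independent sets.
Third, we show that these probabilities determine the gains
(Sections~\ref{Sreg}--\ref{Suniq}). With continuous vertex weights one would
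integrate over the weight of the root. All our weights are 1, so we imitate a
small decrease of the weight by attaching many trees whose roots are rarely
essential.

Several tools are borrowed from the theory of spin glasses. The perturbation is
in the spirit of \cite{AC,GG,Pan13}. Lemma~\ref{Lint} is a version of the
interpolation bound of \cite{FLT,BGT,Salez}, and Lemma~\ref{Lext} uses the
scheme of Aizenman, Sims and Starr \cite{ASS}. Combining such a bound with
convexity, as in Lemma~\ref{Locc}, is familiar from the differentiability of the
Parisi formula \cite{Pan08}. We prove the versions that we need.

\begin{remark}
The minimum size of a vertex cover is $n-I(G)$, so our results apply to it too.
We do not evaluate $\sigma^2(c)$ explicitly, and we do not know whether the
centring may be replaced by $\nu(c)n$.
\end{remark}

\section{Preliminaries}

Throughout, $c>0$ is fixed, $c_n\to c$, and $G_n:=G(n,c_n/n)$. Changing one edge
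changes $I$ by at most 1. Hence $\E I(G_n)/n\to\nu:=\nu(c)$, and
$\Var I(G_n)=O(n)$ by the Efron--Stein inequality. We write $|G|$ and $e(G)$ for
the numbers of vertices and edges. For the Mecke formula and the Poincar\'e
inequality for Poisson processes, see \cite{LP}.

\subsection{Energies}
Vertices may have real weights $w_v<2$; the weights are 1 unless we say
otherwise. For a multigraph $G$ on $V$, let
\[
 \cH_G(x):=\sum_{v}w_vx_v-2\sum_{uv\in E(G)}x_ux_v,\qquad x\in\{0,1\}^V .
\]
We call $v$ \emph{occupied} if $x_v=1$. If both ends of an edge are occupied,
then vacating one of them increases $\cH_G$. Thus $\max\cH_G$ is the maximum
weight of an independent set, which we still denote by $I(G)$.

\subsection{Environments}
A \emph{landscape} is a possibly random function $\cH:\{0,1\}^V\to\mathbb R$,
with $V$ finite. Let the \emph{terminals} $i_1,i_2,\dots$ be uniform in $V$,
independent of each other and of $\cH$. For a \emph{pattern}
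$\sigma\in\{0,1\}^r$, let
\[
 g(\sigma):=\max\cH-\max\{\cH(x):(x_{i_1},\dots,x_{i_r})=\sigma\}\in[0,\infty].
\]
The array of all $g(\sigma)$ lies in a compact metrizable space. An
\emph{environment} is such a random array, or a limit in distribution of such
arrays.

A \emph{test} is a function $\chi:\{0,1\}^r\to\mathbb R$. Given an environment,
define
\[
 \Delta(\chi):=\max_\sigma\bigl(\chi(\sigma)-g(\sigma)\bigr),
 \qquad X(\chi):=\E\Delta(\chi).
\]
For a landscape, $\Delta(\chi)$ is the change in the maximum when
$\chi(x_{i_1},\dots,x_{i_r})$ is added to $\cH(x)$. Since
$\min_\sigma g(\sigma)=0$, it is a bounded continuous function of the array. The
functional $X$ is convex and 1-Lipschitz in the maximum norm. We write
$\chi\sqcup\chi'$ for the sum of two tests placed on disjoint lists of
terminals. An environment is \emph{regular} if the following hold.
\begin{enumerate}
\item[(R1)] $X(\chi\sqcup\chi')=X(\chi)+X(\chi')$ for all tests $\chi,\chi'$.
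\item[(R2)] For all tests $\chi_1,\dots,\chi_d$ there are probability measures
$P_1,\dots,P_d$ on their patterns such that $P_1\otimes\dots\otimes P_d$ is a
subgradient of $X$ at $\chi=\chi_1\sqcup\dots\sqcup\chi_d$. That is,
\[
 X(\chi+h)\ge X(\chi)+\int h\dd(P_1\otimes\dots\otimes P_d)
\]
for every test $h$ on the same terminals.
\end{enumerate}

\subsection{Gadgets and essential roots}
A \emph{gadget} is a finite weighted forest $T$ in which each vertex carries a
finite number of \emph{stubs} (half-edges). It is \emph{plain} if all weights
are 1. We attach $T$ by joining each stub to its own terminal. This amounts to
adding a test, also denoted by $T$: its value at $\sigma$ is the maximum weight
of an independent set of $T$ with no stub leading to an occupied terminal. An
\emph{optimal configuration} is a pattern and such an independent set that
together attain $\Delta(T)$. When we delete vertices or change weights, the
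remaining stubs keep their terminals.

By a \emph{rooted tree} we mean a connected gadget with a root $o$. A vertex is
\emph{essential} if it is occupied in every optimal configuration. For a rooted
tree $T$, let $Y_T:=\Delta(T)-\Delta(T-o)\ge0$; thus $o$ is essential if and
only if $Y_T>0$. Define
\[
 p(T):=\P(Y_T>0),\qquad u(T):=1-p(T),\qquad q(T):=\E Y_T .
\]
Lowering the weight of the root by $\eta\ge0$ changes $Y_T$ to $(Y_T-\eta)_+$.
If $T$ is plain, then $Y_T\le1$, so $q(T)\le p(T)$. In a regular environment,
(R1) and induction give
\begin{equation}\label{toll}
 X(T)=\sum_{v\in T}q(T^v),
\end{equation}
where $T^v$ is the fringe subtree at $v$. This is the analogue of the formula
for the independence number of a tree used in \cite{J20}.

For plain rooted trees $T_1,\dots,T_d$, the \emph{star} $A=\St(T_1,\dots,T_d)$
has a new root, without stubs, joined to their roots. We write $\St_d(T)$ if all
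$T_l$ equal $T$. Let
\[
 C_A:=\Delta\Bigl(\bigsqcup_l T_l\Bigr)-\Delta\Bigl(\bigsqcup_l(T_l-o)\Bigr)
\]
be the cost of vacating the neighbours of the root. If the root of $A$ is given
weight $w$, then $Y_A=(w-C_A)_+$.

\subsection{A perturbation}\label{SSpert}
List as $B_1,B_2,\dots$ all non-degenerate closed coordinate cubes with rational
corners in the spaces $\mathbb R^{\{0,1\}^r}$ of tests, $r\ge1$. List as
$A_1,A_2,\dots$ all stars $\St_d(T)$ with $d>|T|$. In each of these the root is
the only vertex of degree $d$, so it is fixed by all automorphisms.

Let $L\ge2$, and let $k=k(L)\ge L^6$ be large, as specified in Lemma~\ref{Lreg}.
Choose independent tests $\theta_l$ uniformly in $B_l$, and put
$\theta=(\theta_1,\dots,\theta_L)$. To perturb a landscape $\cH$, add to it an
independent $\Po(k)$ number of copies of each of the tests
\[
 \theta_1,\dots,\theta_L,\ A_1,\dots,A_L,
\]
each copy having its own independent uniform terminals. Call the result
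$\cH^\theta$.

For a fixed multigraph $G$ and fixed $\theta$, let $X_{G,\theta}$ be the
functional $X$ of the random landscape $\cH_G^\theta$. Let
$I_L(G):=\E\max\cH_G^\theta$, where we also average over $\theta$. Then $I_L$ is
invariant under isomorphisms, one edge changes it by at most 2, and
\begin{equation}\label{IL}
 I_L(G)=I(G)+O_L(1)\qquad\text{uniformly in }G.
\end{equation}

\section{Main result}\label{Smain}

\begin{theorem}\label{T1}
Let $c>0$. There are real numbers $\kappa(S)$, depending only on $c$ and on the
isomorphism type of the tree $S$, such that the following holds whenever
$c_n\to c$. Let
\[
 M_{n,K}:=\sum_{S}\kappa(S)\prod_{e\in S}
 \Bigl(\mathbf 1\{e\in G_n\}-\frac{c_n}n\Bigr),
\]
summing over all trees $S$ in the complete graph on $n$ vertices with
$1\le e(S)\le K$. Then
\begin{equation}\label{t1a}
 \limsup_{n\to\infty}\frac1n\E\bigl(I(G_n)-\E I(G_n)-M_{n,K}\bigr)^2\le\frac{2c}K .
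\end{equation}
Moreover,
\begin{equation}\label{t1b}
 \frac{I(G_n)-\E I(G_n)}{\sqrt n}\dto N(0,\sigma^2),
 \qquad \frac{\Var I(G_n)}n\to\sigma^2,
\end{equation}
where, summing over unlabelled trees with at least one edge,
\begin{equation}\label{t1c}
 \sigma^2:=\sum_S\frac{c^{e(S)}\kappa(S)^2}{\aut(S)}\in(0,\infty).
\end{equation}
\end{theorem}

Write $\kappa_1$ for the value of $\kappa$ at a single edge.

\begin{corollary}\label{C1}
\textup{(i)} If $2m/n\to c$, then \eqref{t1b} holds for $G(n,m)$, with
$\sigma^2$ replaced by $\sigma^2-c\kappa_1^2/2>0$.

\textup{(ii)} The function $\nu$ is continuously differentiable on $(0,\infty)$,
with $\nu'(c)=\kappa_1/2$.
\end{corollary}

We derive these results from the next theorem, which is proved in
Sections~\ref{Sreg}--\ref{Sproof}.

\begin{theorem}\label{T2}
For every $c>0$ there is a regular environment, with functional $X_*$, such that
for every sequence $c_n\to c$ and every plain gadget $T$,
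\[
 \lim_{L\to\infty}\limsup_{n\to\infty}
 \E\bigl|X_{G_n,\theta}(T)-X_*(T)\bigr|=0 .
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T1}]
Let $S$ be a tree with vertex set $U$. For a set $S'$ of its edges, let
$\widetilde S'$ be the forest $(U,S')$ with independent $\Po(c)$ numbers of
stubs at the vertices. Define
\begin{equation}\label{kappa}
 \kappa(S):=\sum_{S'\subseteq S}(-1)^{e(S)-e(S')}\E X_*(\widetilde S').
\end{equation}

Let $D_eF(G):=F(G+e)-F(G-e)$, and for a set $R$ of edges let
$D_R:=\prod_{e\in R}D_e$. Put $a_R:=\E D_RI_L(G_n)$ and
$v:=\frac{c_n}n(1-\frac{c_n}n)$. We have the orthogonal expansion
\[
 I_L(G_n)=\sum_Ra_R\prod_{e\in R}\Bigl(\mathbf 1\{e\in G_n\}-\frac{c_n}n\Bigr),
\]
in which the product has second moment $v^{|R|}$. Note that
$|D_RI_L|\le2^{|R|}$ for $R\ne\emptyset$. We split the non-empty sets $R$ into
three classes.

First,
\[
 \sum_R|R|\,v^{|R|}a_R^2=v\sum_e\E\bigl(D_eI_L(G_n)\bigr)^2\le2c_nn,
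\]
so the sets with $|R|>K$ contribute at most $2c_nn/K$ to the variance.

Second, if $|R|\le K$ and no component of $R$ is a tree, then $R$ has at most
$|R|$ vertices. These sets contribute $O_K(1)$.

Every remaining set has a tree component $S$ with $e(S)\le K$. Fix such a tree,
with vertex set $U$, and let $G':=G_n-U$ and
$\Psi_S:=\E\bigl(D_SI_L(G_n)\mid G'\bigr)$. Expanding $\Psi_S$ in the same way
gives
\begin{equation}\label{parseval}
 \E\bigl(\Psi_S-\kappa(S)\bigr)^2
 =\bigl(a_S-\kappa(S)\bigr)^2+\sum_{R'}v^{|R'|}a_{S\cup R'}^2,
\end{equation}
where $R'$ ranges over the non-empty edge sets with no vertex in $U$.

Fix $L$ and let $n\to\infty$. With probability $1-o(1)$, no terminal of the
perturbation lies in $U$, and $U$ spans no edge outside $S$. Up to $o(1)$ in
total variation, the edges from $U$ to $G'$ arise from independent $\Po(c)$
numbers of stubs with independent uniform terminals. The bound $2^{e(S)}$ on the
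difference $D_S$ holds for every outcome of the perturbation. Hence, uniformly
in $G'$,
\[
 \Psi_S=\sum_{S'\subseteq S}(-1)^{e(S)-e(S')}
 \E\bigl(X_{G',\theta}(\widetilde S')\mid G'\bigr)+o(1).
\]
Theorem~\ref{T2} applies to $G'$, and $0\le X(\widetilde S')\le|U|$ in every
environment. Thus \eqref{parseval} tends to 0 as $n\to\infty$ and then
$L\to\infty$. Multiply \eqref{parseval} by $v^{e(S)}$ and sum over $S$, noting
that $\sum_Sv^{e(S)}=O_K(n)$. Together with the first two classes, this yields
\[
 \limsup_{L\to\infty}\limsup_{n\to\infty}\frac1n
 \E\bigl(I_L(G_n)-\E I_L(G_n)-M_{n,K}\bigr)^2\le\frac{2c}K .
\]
By \eqref{IL}, this proves \eqref{t1a}.

Let $\sigma_K^2$ be the part of \eqref{t1c} with $e(S)\le K$. Orthogonality
gives $\Var M_{n,K}/n\to\sigma_K^2$. For finitely many non-isomorphic trees, the
sums of $\prod_{e\in S}(\mathbf 1\{e\in G_n\}-c_n/n)$ over their copies $S$,
divided by $\sqrt n$, converge jointly to independent centred normal variables
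with the limiting variances; see \cite{J94} or \cite[Theorem 6.43]{JLR}. Hence
$M_{n,K}/\sqrt n\dto N(0,\sigma_K^2)$. The $\sigma_K^2$ are bounded, by
\eqref{t1a} and $\Var I(G_n)=O(n)$. Letting $K\to\infty$ gives \eqref{t1b}.

Finally, adding an edge to a gadget never increases $X_*$, and joining two
isolated vertices without stubs decreases it by 1. Hence $\kappa_1\le-e^{-2c}$,
and $\sigma^2>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
(i) Choose $c_n$ with $\E e(G_n)=m$. The proof above shows that
\[
 n^{-1/2}\bigl(I(G_n)-\E I(G_n),\,e(G_n)-m\bigr)\dto(\kappa_1W+W',\,W),
\]
where $W\sim N(0,c/2)$ and $W'\sim N(0,\sigma^2-c\kappa_1^2/2)$ are independent.
Conditioned on $|e(G_n)-m|\le\eps\sqrt n$, the graph $G_n$ can be coupled with
$G(n,m)$ so that they differ in at most $\eps\sqrt n$ edges. Letting $\eps\to0$
gives $n^{-1/2}\bigl(I(G(n,m))-\E I(G_n)\bigr)\dto W'$. By Azuma's inequality,
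the mean and variance converge too.

If $\Var W'=0$, then $\kappa(S)=0$ whenever $e(S)\ge2$. Inverting \eqref{kappa}
and using (R1), we get, for the tree $K_{1,d}$ with a centre and $d$ leaves,
\[
 \E X_*(\widetilde K_{1,d})=(d+1)\E X_*(\widetilde K_1)+d\kappa_1 .
\]
The left side is at least $d\E X_*(\widetilde K_1)$. Thus $d\kappa_1\ge-1$ for
all $d$, which contradicts $\kappa_1<0$.

(ii) Let $\nu_n(c):=\E I(G(n,c/n))/n$. Then
$\nu_n'(c_n)=\binom n2n^{-2}\E D_eI(G_n)$. Projecting \eqref{t1a} on the terms
with one edge gives $\E D_eI(G_n)\to\kappa_1$. This holds for every sequence
$c_n\to c$, so $\nu_n'$ converges locally uniformly to a continuous function.
\end{proof}

\section{Regular environments}\label{Sreg}

\begin{lemma}\label{Lreg}
The numbers $k(L)$ can be chosen so that the following holds. For every $L$ and
every deterministic landscape $\cH$, there is a set of \emph{good} values of
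$\theta$, of probability at least $1-1/L$. If $L\to\infty$ along a sequence and
$\theta(L)$ is good for $\cH_L$, then every limit of the environments of
$\cH_L^{\theta(L)}$ is regular.
\end{lemma}

\begin{proof}
Let $F(\theta):=\max\cH^\theta$, and let $x$ be a uniformly random maximizer.
Let $N_{l,\sigma}$ be the number of copies of $\theta_l$ on which $x$ has the
pattern $\sigma$. All expectations in this proof are for fixed $\theta$. The
numbers $P_l(\sigma):=\E N_{l,\sigma}/k$ form a probability vector.

The function $F$ is convex, and $(N_{l,\sigma})$ is a subgradient. The convex
function $\phi:=\E F/k$ has slope in $[0,1]$ in each coordinate. By the
Poincar\'e inequality, $\Var F=O_L(k)$ for $\theta$ within distance 1 of
$\prod_{l\le L}B_l$. Let $b$ be the unit vector of the coordinate $(l,\sigma)$,
and let $0<\eta\le1$. Both $N_{l,\sigma}$ and its mean lie between the
corresponding left and right difference quotients, so
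\[
 \E\Bigl|\frac{N_{l,\sigma}}k-P_l(\sigma)\Bigr|
 \le\frac{\phi(\theta+\eta b)+\phi(\theta-\eta b)-2\phi(\theta)}\eta
 +O_L\Bigl(\frac1{\eta\sqrt k}\Bigr).
\]
The average over $\theta$ of the first term on the right is $O_L(\eta)$. Take
$\eta=k^{-1/4}$. Call $\theta$ good if
\begin{equation}\label{good}
 \sum_{l\le L}\sum_\sigma\E\bigl|N_{l,\sigma}/k-P_l(\sigma)\bigr|\le1/L .
\end{equation}
The constants do not depend on $\cH$. By Markov's inequality, $\theta$ is good
with probability at least $1-1/L$ if $k(L)$ is large enough.

Now consider a convergent sequence as in the statement, with functionals
$X_L\to X$. Given tests $\chi_1,\dots,\chi_d$, there are distinct indices
$l_a=l_a(L)\le L$ with $\theta_{l_a}\to\chi_a$, since the list of cubes contains
arbitrarily small cubes around each $\chi_a$.

The difference $X_L(\theta_{l_1}\sqcup\chi_2)-X_L(\theta_{l_1})$ is the expected
gain from $\chi_2$ when the number of copies of $\theta_{l_1}$ is $1+\Po(k)$
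instead of $\Po(k)$. These laws differ by $O(k^{-1/2})$ in total variation,
which gives (R1).

Next add one further copy of each $\theta_{l_a}$. The law of the patterns of a
uniformly random maximizer on these copies is a subgradient of $X_L$ at
$\bigsqcup_a\theta_{l_a}$. By the Mecke formula, this law gives
$(\sigma_1,\dots,\sigma_d)$ the mass $\E\prod_a(N_{l_a,\sigma_a}/k)$. The
factors have bounded moments of all orders, so by \eqref{good} the mass is
$\prod_aP_{l_a}(\sigma_a)+o(1)$. Passing to a subsequence on which the $P_{l_a}$
converge gives (R2).
\end{proof}

\begin{lemma}\label{Lind}
In a regular environment, let $T_1,\dots,T_d$ be rooted trees and let $T_0$ be
any gadget, possibly empty. In $T_0\sqcup T_1\sqcup\dots\sqcup T_d$, the roots
of $T_1,\dots,T_d$ are essential independently, with probabilities $p(T_l)$.
Almost surely, some optimal configuration leaves all the non-essential ones
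vacant.
\end{lemma}

\begin{proof}
Let $T_l(\eta)$ be $T_l$ with the weight of the root lowered by $\eta>0$.
Outside a countable set of $\eta$, two things hold for all $l\ge1$. First,
$\P(Y_{T_l}=\eta)=0$. Second, as tests, $T_l(\eta-s)=T_l(\eta)+sh_l$ for small
$|s|$. Here $h_l(\sigma)\in\{0,1\}$ is the occupation of the root, which is the
same in all best independent sets of $T_l(\eta)$ for the pattern $\sigma$.

Fix such an $\eta$, and let $\chi:=T_0\sqcup\bigsqcup_{l\ge1}T_l(\eta)$. For any
test $h$, the right and left derivatives of $s\mapsto X(\chi+sh)$ at 0 are
$\E\max h(\sigma)$ and $\E\min h(\sigma)$, with $\sigma$ ranging over the
optimal patterns. For $h=h_l$, both equal $\P(Y_{T_l}>\eta)$ by (R1). Hence
$h_l$ almost surely takes a single value $\xi_l(\eta)$ on the optimal patterns.
For $h=\prod_{l\in J}h_l$, both derivatives therefore equal
$\E\prod_{l\in J}\xi_l(\eta)$, and by (R2) this is
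$\prod_{l\in J}\int h_l\dd P_l$. So the $\xi_l(\eta)$ are independent, with
means $\P(Y_{T_l}>\eta)$.

There are finitely many configurations, and the value of each is linear in
$\eta$. Thus, as $\eta\downarrow0$ along a sequence, $(\xi_l(\eta))_l$ is
eventually equal to the root occupations $(\xi_l)_l$ of a configuration that is
optimal for $\eta=0$. The $\xi_l$ are independent with means $p(T_l)$, and
$\xi_l=1$ if the $l$th root is essential. The probability of this last event is
minus the right derivative at 0 of $X$ when only the $l$th weight is lowered. By
(R1) it is also $p(T_l)$. Hence $\xi_l$ is almost surely the indicator that the
$l$th root is essential.
\end{proof}

\begin{lemma}\label{Lstar}
Fix a regular environment, a finite set $\cT$ of plain rooted trees and
$\gamma\in(0,1)$. There is $B<\infty$ such that every star
$A=\St(T_1,\dots,T_d)$ with all $T_l\in\cT$ satisfies
\[
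 \prod_lu(T_l)\le q(A)\le\P(C_A<1)\le\P(C_A\le1)
 \le B\prod_l\bigl(u(T_l)+\gamma\bigr).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{Lind}, $C_A=0$ with probability $\prod_lu(T_l)$. Since
$q(A)=\E(1-C_A)_+$, only the last inequality remains.

Choose $\eta>0$ with $\P(Y_T\le\eta)\le u(T)+\gamma/2$ for all $T\in\cT$. Let
$N$ be the number of essential roots in $\bigsqcup_lT_l(\eta)$. Then
\[
 \Delta\Bigl(\bigsqcup_l(T_l-o)\Bigr)\le\Delta\Bigl(\bigsqcup_lT_l(\eta)\Bigr)
 \le\Delta\Bigl(\bigsqcup_lT_l\Bigr)-\eta N,
\]
so $C_A\ge\eta N$. With $z=\gamma/2$, Lemma~\ref{Lind} gives
\[
 \P(C_A\le1)\le z^{-1/\eta}\E z^N
 \le z^{-1/\eta}\prod_l\bigl(\P(Y_{T_l}\le\eta)+z\bigr).\qedhere
\]
\end{proof}

\section{Essential roots determine the gains}\label{Suniq}

For plain rooted trees $T$ and $A$, let $T*A^j$ be obtained by joining the root
of $T$ to the roots of $j$ copies of $A$. Its root is the root of $T$. In a
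regular environment, (R1) gives
\begin{equation}\label{sym}
 q(T)-q(T*A)=X(T)+X(A)-X(T*A)=q(A)-q(A*T)\ge0 .
\end{equation}
Define
\[
 \delta(A,T):=q(A*T)-u(T)q(A).
\]
The next lemma says that if $\delta(A,T)$ is much smaller than $q(A)$, then
attaching $j$ copies of $A$ acts, to first order, like lowering the weight of
the root by $jq(A)$.

\begin{lemma}\label{Lstep}
In a regular environment, let $T$ and $A$ be plain rooted trees, let $j\ge1$,
and put $T':=T*A^j$. Then $\delta(A,T)\ge0$, $p(T')\le p(T)$, and
\[
 0\le jq(A)p(T)-\bigl(q(T)-q(T')\bigr)
 \le j\delta(A,T)+3jq(A)\bigl(p(T)-p(T')\bigr)^{1/3}.
\]
\end{lemma}

\begin{proof}
For $s\in[0,1]$, let $p_s$ be the value of $p$ for $A$ with root weight $s$.
Then $p_s=\P(Y_A>1-s)$, so $\int_0^1p_s\dd s=q(A)$.

Take the disjoint union of $T$ and $j$ copies of $A$. For $i\in\{1,j\}$, give
the roots of the first $i$ copies the weight $s$, and the roots of the other
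copies the weight 0. Let $b_i(s)$ be the value of $\Delta$ for this gadget, and
let $a_i(s)$ be the value when the root of $T$ is deleted. These functions are
non-decreasing, convex and piecewise linear, and $a_i\le b_i$. The value
$b:=b_i(0)$ does not depend on $i$.

If we join the root of $T$ to the first $i$ roots and take $s=1$, the value
becomes $\max(a_i(1),b)$. Hence, using (R1),
\[
 q(T)=\E\bigl(b-a_i(0)\bigr),\qquad q(T*A^i)=\E\bigl(b-a_i(1)\bigr)_+,\qquad
 p(T')=\P\bigl(a_j(1)<b\bigr).
\]
In particular,
\[
 q(T)-q(T*A^i)=\int_0^1\E\bigl[a_i'(s);\,a_i(s)<b\bigr]\dd s .
\]

For almost every $s$, the functions $a_i$ and $b_i$ are almost surely
differentiable at $s$. Fix such an $s\in(0,1)$. The derivative is then the
number of occupied roots of weight $s$ in any optimal configuration. By
Lemma~\ref{Lind}, it equals the number of essential ones and has the law
$\Bin(i,p_s)$. Put
\[
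 \eps_i(s):=\E\bigl[a_i'(s);\,a_i(s)\ge b\bigr]-ip_su(T).
\]
Then
\begin{equation}\label{inteps}
 \int_0^1\eps_i(s)\dd s=iq(A)p(T)-\bigl(q(T)-q(T*A^i)\bigr).
\end{equation}
For $i=1$ this equals $\delta(A,T)$, by \eqref{sym}.

The event $a_i(s)=b_i(s)$ says that the root of $T$ is not essential in the
disjoint union. By Lemma~\ref{Lind}, it has probability $u(T)$ and is
independent of $b_i'(s)$. On this event $a_i(s)\ge b$, and $a_i'(s)=b_i'(s)$
because $a_i\le b_i$. Therefore
\begin{equation}\label{eps}
 \eps_i(s)=\E\bigl[a_i'(s);\,b\le a_i(s)<b_i(s)\bigr]\ge0 .
\end{equation}
This proves $\delta(A,T)\ge0$ and the lower bound in the lemma.

Let $d:=p(T)-p(T')$ and $m_s:=jp_s$. For $i=j$, the event in \eqref{eps} has
probability $p(T)-\P(a_j(s)<b)\le d$. Hence $d\ge0$, and by the Cauchy--Schwarz
inequality,
\begin{equation}\label{large}
 \eps_j(s)\le\bigl((m_s^2+m_s)d\bigr)^{1/2}.
\end{equation}

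We need a second bound for small $m_s$. Suppose that, in the gadget defining
$a_j(s)$, the first root is the only essential one among the $j$ roots. By
Lemma~\ref{Lind}, some optimal configuration leaves the others vacant. Thus
$a_1(s)=a_j(s)$, and $a_1'(s)=1$. By symmetry between the copies,
\[
 \E\bigl[a_j'(s);\,a_j(s)\ge b\bigr]
 \le\E\bigl[a_j'(s);\,a_j'(s)\ge2\bigr]+j\E\bigl[a_1'(s);\,a_1(s)\ge b\bigr].
\]
Consequently,
\begin{equation}\label{small}
 \eps_j(s)\le m_s^2+j\eps_1(s).
\end{equation}
Using \eqref{small} when $m_s\le d^{1/3}$ and \eqref{large} otherwise, we obtain
$\eps_j(s)\le j\eps_1(s)+3d^{1/3}m_s$. Integrate and use \eqref{inteps}.
\end{proof}

\begin{lemma}\label{Luniq}
Suppose that two regular environments have the same function $p$ on plain rooted
trees, and that $0<p(T_\circ)<1$ for some plain rooted tree $T_\circ$. Then they
have the same functional $X$ on plain gadgets.
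\end{lemma}

\begin{proof}
Mark the quantities of the second environment by primes, and put $Q:=q+q'$. By
\eqref{toll} and (R1), it suffices to show that $q=q'$.

Let $\cT$ be a finite set of plain rooted trees and let $\eps\in(0,1)$. We claim
that there is a star $A$ with
\begin{equation}\label{pin}
 0<Q(A)<\eps,\qquad \delta(A,T)+\delta'(A,T)\le\eps Q(A)\quad(T\in\cT).
\end{equation}
By Lemma~\ref{Lstar}, $A=\St_d(T_\circ)$ has $0<Q(A)<\eps$ for large $d$. Start
with this star. As long as some $T\in\cT$ violates \eqref{pin}, replace $A$ by
the star $A*T$. This does not increase $Q(A)$, and multiplies it by more than
$u(T)+\eps$. After steps with $T_1,\dots,T_r$, the value $Q(A)$ is thus at least
a positive constant times $\prod_l(u(T_l)+\eps)$. By Lemma~\ref{Lstar}, it is at
most a constant times $\prod_l(u(T_l)+\eps/2)$. The ratio of these products is
at least $(1+\eps/3)^r$, so the procedure stops.

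Hence there are stars $A^{(m)}$ and a number $\lambda\in[0,1]$ such that, as
$m\to\infty$,
\[
 0<Q(A^{(m)})\to0,\qquad \frac{q(A^{(m)})}{Q(A^{(m)})}\to\lambda,\qquad
 \frac{\delta(A^{(m)},T)+\delta'(A^{(m)},T)}{Q(A^{(m)})}\to0
\]
for every plain rooted tree $T$.

Fix $T$ and an integer $\Lambda\ge1$. Put $K:=\Lambda^6$ and $\tau:=\Lambda/K$.
Define $T_0:=T$ and, for $i<K$, $T_{i+1}:=T_i*(A^{(m)})^j$ with
$j:=\lceil\tau/Q(A^{(m)})\rceil$. By Lemma~\ref{Lstep}, we can choose $m$,
depending on $T_i$, so large that
\[
 \bigl|q(T_i)-q(T_{i+1})-\lambda\tau p(T_i)\bigr|
 \le\frac\tau K+3\tau\bigl(p(T_i)-p(T_{i+1})\bigr)^{1/3},
\]
and the same holds with $q'$ and $1-\lambda$. The differences
$p(T_i)-p(T_{i+1})$ are non-negative with sum at most 1. So the right sides have
sum at most $\tau+3\tau K^{2/3}\le4/\Lambda$. With
$\Sigma:=\tau\sum_{i<K}p(T_i)$, we get
\[
 |q(T)-q(T_K)-\lambda\Sigma|\le\frac4\Lambda,\qquad
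 |q'(T)-q'(T_K)-(1-\lambda)\Sigma|\le\frac4\Lambda .
\]
It follows that $\Lambda p(T_K)\le\Sigma\le10$, so $q(T_K)$ and $q'(T_K)$ are at
most $10/\Lambda$. Letting $\Lambda\to\infty$ yields
\[
 (1-\lambda)q(T)=\lambda q'(T)\qquad\text{for every }T.
\]
A single vertex without stubs has $q=q'=1$. Thus $\lambda=1/2$, and $q=q'$.
\end{proof}

\section{An extremal environment}\label{Sext}

Let $\se(\sigma_1,\sigma_2):=-2\sigma_1\sigma_2$ be the test that adds an edge
between two terminals.

\begin{lemma}\label{Lint}
Let $T$ be a gadget with $2m$ stubs, and let $\Gamma$ be the multigraph obtained
by pairing the stubs uniformly at random. In every regular environment,
\[
 \E I(\Gamma)\le X(T)-mX(\se)+O(m^{2/3}),
\]
with an absolute implied constant.
\end{lemma}

\begin{proof}
We may assume $m\ge1$. For $2i+l\le2m$, choose uniformly at random $i$ disjoint
pairs of stubs and $l$ further stubs. Join the pairs, attach the $l$ stubs to
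terminals, and ignore the remaining $f=2m-2i-l$ \emph{free} stubs. Maximizing
over the occupations in $T$ gives a random test $\chi$. Let
$Z(i,l):=\E X(\chi)+iX(\se)$.

In any landscape, let $Y_v$ be the decrease of the maximum when $v$ is required
to be vacant. Adding an edge $vw$ decreases the maximum by
\[
 \min(2,Y_v,Y_w)=\int_0^2\mathbf 1\{Y_v>s\}\mathbf 1\{Y_w>s\}\dd s .
\]
Suppose that $f\ge2$, and apply this to $\cH+\chi$, keeping the vertices of $T$
as variables, where $\cH$ is a landscape approximating the environment. Let
$y_s$ be the fraction of free stubs whose vertex has $Y_v>s$, and let $z_s$ be
the fraction of vertices of $\cH$ with $Y_v>s$. The mean loss is
$\E\int_0^2y_sz_s\dd s$ for attaching a free stub, and $\E\int_0^2z_s^2\dd s$
for joining two new terminals. For joining two free stubs it is at least
$\E\int_0^2y_s^2\dd s-2/f$. By (R1), the second of these losses tends to
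$-X(\se)$. Since $y_s^2+z_s^2\ge2y_sz_s$, we obtain in the limit
\begin{equation}\label{walk}
 \tfrac12Z(i,l)+\tfrac12Z(i+1,l)\le Z(i,l+1)+1/f .
\end{equation}

Let $f_0:=\lceil m^{2/3}\rceil$. Start a random walk at $(0,2m-f_0)$. At each
step decrease $l$ by 1, and increase $i$ by 1 with probability $1/2$. Then $f$
performs a simple random walk. Stop when $l=0$ or $f\le f_0/2$. By Kolmogorov's
inequality, the second case has probability $O(m^{-1/3})$. At the final point,
therefore, $\E(m-i)=\E(f+l)/2=O(m^{2/3})$.

Each edge changes a maximum by at most 2. So the initial value of $Z$ is
$X(T)+O(m^{2/3})$, and the mean of the final value is $Z(m,0)+O(m^{2/3})$. The
errors in \eqref{walk} have sum $O(m^{1/3})$. Since
$Z(m,0)=\E I(\Gamma)+mX(\se)$, the lemma follows.
\end{proof}

To cut $G_n$ into gadgets, let $t:=\min(c,1)/2$ and $c':=c-t$. Colour each edge
independently red with probability $t/c_n$, and otherwise blue. The red graph is
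the subcritical graph $G(n,t/n)$. It is classical \cite{JLR} that for each tree
$S$ it has $\rho_Sn+o_{\mathrm p}(n)$ components isomorphic to $S$, where
$\rho_S>0$ and $\sum_S\rho_S|S|=1$.

Let $\Gamma_n$ consist of the red graph, with the edges of its cyclic components
deleted, and an independent blue multigraph having $\Po(c'n/2)$ edges with
independent uniform ends. We can couple $G_n$ and $\Gamma_n$ so that the
expected number of edges in which they differ is $o(n)$. Regard each red
component as a gadget, whose stubs are the blue half-edges. Given these gadgets,
the blue edges of $\Gamma_n$ form a uniformly random pairing.

Put $\rho:=\sum_S\rho_S$, and let $\bS$ be a random tree with law
$(\rho_S/\rho)_S$; thus $\E|\bS|=1/\rho$. Let $\bT$ be $\bS$ with independent
$\Po(c')$ numbers of stubs at the vertices.

\begin{lemma}\label{Lext}
There is a regular environment whose functional $X_*$ satisfies
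\begin{equation}\label{ext}
 \rho\E X_*(\bT)-\frac{c'}2X_*(\se)\le\nu .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Gamma^{(j)}$ consist of $j$ independent copies of $\bS$, with $N_j$
vertices in all, and $\Po(c'N_j/2)$ further edges with independent uniform ends.
It can be coupled with $\Gamma_{\lfloor j/\rho\rfloor}$ so that they differ, in
expectation, in $o(j)$ vertices and edges. Fix $L$ and let
$\beta_j:=\E I_L(\Gamma^{(j)})$. By \eqref{IL}, $\beta_j/j\to\nu/\rho$, so
\begin{equation}\label{liminf}
 \liminf_{j\to\infty}(\beta_{j+1}-\beta_j)\le\nu/\rho .
\end{equation}

Condition on the trees of $\Gamma^{(j+1)}$, the last one being $\bS$, and let
$\Gamma^-$ be the multigraph induced on the first $j$ trees. We obtain
$\Gamma^{(j)}$ from $\Gamma^-$ by adding a Poisson number of uniform edges, with
mean $c'|\bS|N_j/(2N_{j+1})$. In particular, the laws of $\Gamma^-$ and
$\Gamma^{(j)}$ differ by $o(1)$ in total variation. We obtain $\Gamma^{(j+1)}$
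from $\Gamma^-$ by attaching $\bS$ with $\Po(c'N_j/N_{j+1})$ stubs at each
vertex, and adding $o(1)$ edges inside $\bS$ in expectation. The expected number
of terminals of the perturbation in $\bS$ is also $o(1)$. Both increments are
$O_L(|\bS|)$ in conditional expectation, so dominated convergence gives
\[
 \beta_{j+1}-\beta_j=\E\Phi(X_{\Gamma^{(j)},\theta})+o(1),\qquad
 \Phi(X):=\E\bigl[X(\bT)-X(\se^{\sqcup M})\bigr].
\]
Here $\se^{\sqcup M}$ is a disjoint sum of $M\sim\Po(c'|\bS|/2)$ copies of
$\se$, and the expectation defining $\Phi$ is over $\bT$ and $M$.

Since $\Phi\ge0$, it follows from \eqref{liminf} that there are a multigraph
$\Gamma$ and a value $\theta$, good for $\cH_\Gamma$, with
$\Phi(X_{\Gamma,\theta})\le(\nu/\rho+1/L)/(1-1/L)$. Let $L\to\infty$ and take a
limit of the environments. It is regular by Lemma~\ref{Lreg}, and
$\Phi(X_*)\le\nu/\rho$ by dominated convergence. By (R1) and $\E M=c'/(2\rho)$,
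this is \eqref{ext}.
\end{proof}

We fix this environment, which depends only on $c$, and mark its quantities by
an asterisk.

Let $A$ be one of the stars $A_l$ of Section~\ref{SSpert}. A \emph{copy} of $A$
in a graph is an embedding as an induced subgraph such that the number of edges
leaving the image at each vertex equals the number of stubs there. By the second
moment method, the number of copies in $G_n$, divided by $n$, converges in
probability to a positive constant. For $x\in\{0,1\}^n$, let $\occ_A(x)$ be the
fraction of copies whose root is occupied. Define the interval
\[
 J_A:=\bigl[\P_*(C_A<1),\ \P_*(C_A\le1)\bigr].
\]

\begin{lemma}\label{Locc}
If $x$ is any random vector, coupled with $G_n$, such that
$\cH_{G_n}(x)\ge I(G_n)-o_{\mathrm p}(n)$, then $\dist(\occ_A(x),J_A)\to0$ in
probability.
\end{lemma}

\begin{proof}
Let $|\eta|<1$. Give the weight $1+\eta$ to the root of every red component
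that, with its blue stubs, is a copy of $A$. Let $I_\eta$ be the maximum weight
of an independent set of $G_n$, and let $\rho_A:=\rho\P(\bT\cong A)>0$.

Changing the presence or colour of one edge changes $I_\eta$ by $O(1)$. Hence
$\Var I_\eta=O(n)$, and passing to $\Gamma_n$ changes the mean by $o(n)$. In
$\Gamma_n$, the expected number of gadgets isomorphic to $A$ that span a blue
edge is $O(1)$, so we may reweight all gadgets isomorphic to $A$. Apply
Lemma~\ref{Lint} conditionally on the gadgets. By (R1), the bound
$0\le X_*(T)\le2|T|$ and \eqref{ext},
\begin{equation}\label{up}
 \frac{\E I_\eta}n\le\nu+\rho_A\E_*\bigl[(1+\eta-C_A)_+-(1-C_A)_+\bigr]+o(1).
\end{equation}

Given the uncoloured graph $G_n$, every copy of $A$ has the same probability of
being a red component. Thus, simultaneously for all $x\in\{0,1\}^n$,
\[
 \E(I_\eta\mid G_n)\ge\cH_{G_n}(x)+\eta\rho_An\occ_A(x)-o_{\mathrm p}(n).
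\]
The left side is $\E I_\eta+o_{\mathrm p}(n)$. For $x$ as in the statement,
\eqref{up} therefore gives
\[
 \eta\occ_A(x)\le\E_*\bigl[(1+\eta-C_A)_+-(1-C_A)_+\bigr]+o_{\mathrm p}(1).
\]
Divide by $\eta$, and let $\eta\downarrow0$ and $\eta\uparrow0$.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{Sproof}

We first transfer Lemma~\ref{Locc} from the copies inside $G_n$ to the copies
added by the perturbation. Fix $L$ and $A\in\{A_1,\dots,A_L\}$. Let $G^+$ be
$G_n$ with the $r\sim\Po(k)$ added copies of $A$ attached as actual vertices.
Let $x$ be a uniformly random maximizer of $\cH_{G^+}$ plus the rest of the
perturbation, and let $N_A$ be the number of added copies whose root is
occupied.

Condition on $r$, and let $G'':=G(n+r|A|,c_n/n)$. Up to $o(1)$ in total
variation, a random relabelling of $G^+$, with its $r$ added copies marked, is
distributed as $G''$ with $r$ independent uniformly chosen copies of $A$ marked.
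To see this, let $W$ be the number of $r$-tuples of disjoint, non-adjacent
copies in $G''$. Each copy meets or is adjacent to only $O(1)$ others. Hence
such tuples form a fraction $1-o_{\mathrm p}(1)$ of all $r$-tuples, and
$W/\E W\to1$ in $L^1$. We may therefore bias the law of $G''$ by $W$. This
amounts to conditioning on a uniformly placed $r$-tuple being of this kind. The
rest of the graph is then $G_n$, and each marked vertex has a uniformly random
set of outside neighbours of the prescribed size, as claimed.

At a further cost $o(1)$, the remaining terminals of the perturbation may be
taken uniform in the whole graph. Then $x$ is chosen without reference to the
marks, and $\cH_{G''}(x)\ge I(G'')-O_{\mathrm p}(1)$. Given $G''$ and $x$, we
have $N_A\sim\Bin(r,\occ_A(x))$. Lemma~\ref{Locc} applies to $G''$, and
averaging over $r$ gives
\begin{equation}\label{NA}
 \limsup_{n\to\infty}\E\dist(N_A/k,J_A)\le2k^{-1/2}\le2L^{-3}.
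\end{equation}

Let $\omega_A:=\E(N_A/k\mid G_n,\theta)$. The root of an added copy is occupied
if its cost is less than 1, and vacant if its cost is greater than 1. The Mecke
formula thus yields
\begin{equation}\label{omega}
 \P_{G_n,\theta}(C_A<1)\le\omega_A\le\P_{G_n,\theta}(C_A\le1),
\end{equation}
where the probabilities refer to the environment of $\cH_{G_n}^\theta$ for fixed
$G_n$ and $\theta$.

Call the pair $(G_n,\theta)$ \emph{typical} if
\begin{enumerate}
\item[(a)] $\theta$ is good for $\cH_{G_n}$;
\item[(b)] $\dist(\omega_A,J_A)\le1/L$ for $A=A_1,\dots,A_L$;
\item[(c)] $G_n$ has at least $\frac12e^{-c}n$ isolated vertices and at least
$\frac14ce^{-2c}n$ isolated edges.
\end{enumerate}
By Lemma~\ref{Lreg}, \eqref{NA} and the inequalities of Jensen and Markov, the
pair is typical with probability at least $1-3/L-o(1)$ as $n\to\infty$.

Suppose that the theorem fails for a plain gadget $T^\dagger$. Since
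$0\le X(T^\dagger)\le|T^\dagger|$, there are $\eps>0$ and a sequence
$L\to\infty$ such that, for each of these $L$ and for arbitrarily large $n$,
some typical pair satisfies
\[
 |X_{G_n,\theta}(T^\dagger)-X_*(T^\dagger)|\ge\eps .
\]
Choose one such pair for each $L$, with $n$ so large that the expected number of
terminals of the perturbation is at most $n/L$. Take a limit of the
environments. It is regular by (a), and
$|X(T^\dagger)-X_*(T^\dagger)|\ge\eps$.

By (b), \eqref{omega} and the portmanteau theorem, every star $A=A_l$ satisfies
\[
 \P(C_A<1)\le\P_*(C_A\le1),\qquad \P_*(C_A<1)\le\P(C_A\le1).
\]
Let $T$ be any plain rooted tree, and take $A=\St_d(T)$. Take $d$th roots and
let $d\to\infty$. By Lemma~\ref{Lstar}, the two inequalities become
$u(T)\le u_*(T)$ and $u_*(T)\le u(T)$. Thus $p=p_*$ on plain rooted trees.

Let $T_\circ$ be a single vertex with one stub. If its terminal is an isolated
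vertex untouched by the perturbation, then $Y_{T_\circ}=0$. If the terminal lies
on an isolated edge untouched by the perturbation, then $Y_{T_\circ}=1$. By (c),
both values have positive probability in the limit, so $0<p(T_\circ)<1$.

Lemma~\ref{Luniq} now gives $X(T^\dagger)=X_*(T^\dagger)$, a contradiction. This
proves Theorem~\ref{T2}, and with it Theorem~\ref{T1} and Corollary~\ref{C1}.
\qed

\end{document}
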